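# Mordell–Weil ranks determine the isogeny class of an elliptic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Parshin and Zarhin asked whether two abelian varieties over a number field $K$ must be isogenous if they have the same rank over every finite extension of $K$. We prove unconditionally that they are isogenous over $K$ when one of them is an elliptic curve. We also prove that they are isogenous over $\bar K$ when every geometric simple factor of one of them has dimension at most three or is a hyperelliptic Jacobian.

## 1. Introduction

### The problem and previous work

Faltings [F] proved that the isogeny class of an abelian variety $A$ over a number field $K$ is determined by its Frobenius polynomials. Hall and Perucca [HP] proved that, under a positive rank hypothesis, it is determined by the orders of the reductions of $A(K)$. The following question of Parshin and Zarhin [PZ] (see also [MR2], [C]) allows no local data at all.

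> **Question.** If $\operatorname{rank}A(L)=\operatorname{rank}B(L)$ for every finite extension $L/K$, are $A$ and $B$ isogenous?

To my knowledge the question has remained open even for elliptic curves. The closest results use finer invariants than the rank.

* Chiu [C, Theorem 1.8] proved that two elliptic curves are isogenous if their $p$-Selmer groups agree over every finite extension, for all but finitely many $p$.
* Mazur and Rubin [MR2] showed that a single Selmer group does not suffice. There are non-isogenous elliptic curves over $\mathbf Q$ whose quadratic twists have isomorphic $4$-Selmer groups over every number field.
* Kim and Yu [KY] proved that the fields generated by single *torsion* points determine the isogeny class of an elliptic curve. For the fields generated by arbitrary points, they proved that equal collections force rank growth in the same cyclic extensions of a given prime degree, with finitely many exceptions.

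There are also strong theorems on ranks in extensions. Mazur and Rubin [MR3] construct extensions in which a given simple abelian variety gains no points. Koymans–Pagano [KP], Alpöge–Bhargava–Ho–Shnidman [ABHS] and Zywina [Z1] construct abelian varieties of positive rank that gain no rank in a given quadratic extension. Here both varieties are given, and one must gain rank while the other does not.

### Results

**Theorem A.** *Let $E$ be an elliptic curve and $A$ an abelian variety over a number field $K$. If $\operatorname{rank}E(L)=\operatorname{rank}A(L)$ for every finite extension $L/K$, then $A$ is $K$-isogenous to $E$.*

Say that an abelian variety $J$ is *separated from $A$ in degree $\ell$* if there are number fields $K\subset L_0\subset L$, with $L/L_0$ cyclic of degree $\ell$, such that
$$\operatorname{rank}J(L)>\operatorname{rank}J(L_0),\qquad A(L)=A(L_0),$$
and if $L/L_0$ can moreover be chosen ramified above an arbitrarily large prime.

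**Theorem B.** *Let $E$ and $A$ be elliptic curves over $K$ that are not $K$-isogenous. Then $E$ is separated from $A$ in degree $2$ or $3$. Degree $2$ works unless both curves have geometric complex multiplication by $\mathbf Q(\sqrt{-3})$.*

Call a geometrically simple abelian variety *admissible* if it has dimension at most $3$ or is geometrically isogenous to a hyperelliptic Jacobian.

**Theorem C.** *Let $J,A,B$ be nonzero abelian varieties over $K$.*

1. *If $J$ is admissible and $\operatorname{Hom}_{\bar K}(J,A)=0$, then $J$ is separated from $A$ in degree $2$.*
2. *Suppose all simple factors of $A_{\bar K}$ are admissible. If $A$ and $B$ have the same rank over every finite extension of $K$, then they are isogenous over $\bar K$.*

We also obtain the analogue, for arbitrary points, of the isogeny theorem of Kim and Yu.

**Corollary D.** *Let $E,A$ be elliptic curves over $K$. If all but finitely many of the fields $K(x)$, $x\in E(\bar K)$, have the form $K(x')$ with $x'\in A(\bar K)$, then $E$ and $A$ are $K$-isogenous.*

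We do not settle the Question for arbitrary abelian varieties, and Theorem C(2) gives only a geometric isogeny.

### Method

A cover of $\mathbf P^1$ mapping to $J$ produces new points of $J$ over its fibres. We must show that the corresponding twist of $A$ has rank zero for some fibre.

In [HP], Kummer theory is used to find primes at which independent points have prescribed local behaviour. We take a similar step for Selmer classes, changing local conditions at auxiliary primes as in [CSS] and [MR1]. As in [KP], [Z1] and [Z2], Kai's theorem supplies a fibre with the prescribed bad primes. The preliminary choice of an isogenous variety with extremal Selmer ratio is suggested by Smith's work [S].

The new step concerns the higher descents, which the examples of [MR2] make unavoidable. We arrange that the first descent leaves only classes coming from the whole family, and we deduce the same for the entire $\ell^\infty$-Selmer group. Over the fixed field of a Frobenius element that distinguishes $J$ from $A$, the family has only finitely many such classes.

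## 2. Quoted results

Besides class field theory and standard facts on abelian varieties, we use the following.

**(Q1)** (Kai [K, Proposition 13.2]; see also [Z2, §2].) Let $l_0,\dots,l_n$ be pairwise non-proportional binary linear forms over a number field $F$. Let $\Sigma'$ be a sufficiently large finite set of primes, with a nonempty open subset of $F_v^2$ given for each $v\in\Sigma'$. Then some $(x,y)\in\mathcal O_{F,\Sigma'}^2$ lies in all these open sets and makes the $l_i(x,y)$ generate distinct nonzero prime ideals of $\mathcal O_{F,\Sigma'}$. (The cited statement concerns forms $x-e_iy$. A change of variables and rescaling reduce to that case.)

**(Q2)** (Non-commutative rank; see [IQS].) Let $V_1,V_2$ be vector spaces of equal finite dimension over a field $k$. Let $\mathcal B\subset\operatorname{Hom}(V_1,V_2)$ be a subspace such that $\dim\sum_{f\in\mathcal B}f(V')\ge\dim V'$ for every subspace $V'\subset V_1$. Then, for some $r$, an $r\times r$ matrix with entries in $\mathcal B$ defines an isomorphism $V_1^r\to V_2^r$.

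The case of finite $k$ follows from that of $\bar k$. Indeed, the largest subspace of maximal deficiency is Galois stable, and a matrix over a finite extension gives a larger matrix over $k$ by restriction of scalars.

**(Q3)** (Faltings [F].) A $K$-isogeny class contains finitely many $K$-isomorphism classes. It is determined by almost all of its Frobenius polynomials.

**(Q4)** (Khare–Larsen [KL], with Tate's isogeny theorem.) If $\operatorname{Hom}_{\bar K}(J,A)=0$, then $J$ and $A$ have coprime Frobenius polynomials at infinitely many primes of $K$.

**(Q5)** (Marcucci–Naranjo [MN].) The Prym map from double covers of genus one curves branched at six points to complex abelian threefolds with polarization of type $(1,1,2)$ is birational.

## 3. Balanced local conditions

Fix a prime $\ell$ and put $k=\mathbf F_\ell$. For a field $F\supset\mu_\ell$ of characteristic zero, write $H(F)=F^\times/F^{\times\ell}$ additively, and let $[a]$ be the class of $a$. An identification $\mu_\ell\cong k$ gives $H^1(F,W)=H(F)\otimes W$ for each finite-dimensional $k$-space $W$ with trivial action.

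A *system* on $W$ is a pair $(H,C)$, where $H$ is a finite-dimensional $k$-space and $C\subset H\otimes W$ is a subspace. For $W'\subset W$ put
$$\nu_C(W')=\dim\bigl(C\cap(H\otimes W')\bigr)-\tfrac12\dim H\cdot\dim W'.$$
The system is *balanced* if $\nu_C\le0$ and $\nu_C(W)=0$. We record four elementary facts.

* **(S1)** $\nu_C(W'+W'')+\nu_C(W'\cap W'')\ge\nu_C(W')+\nu_C(W'')$.
* **(S2)** For two systems on the same $W$, the function attached to $(H_1\oplus H_2,C_1\oplus C_2)$ is $\nu_{C_1}+\nu_{C_2}$.
* **(S3)** If $(H,C_i)$ is balanced on $W_i$ for $i=1,2$, then $(H,C_1\oplus C_2)$ is balanced on $W_1\oplus W_2$. Indeed, its value on $W'$ is at most $\nu_{C_1}(W'\cap W_1)+\nu_{C_2}(\mathrm{pr}_2W')$.
* **(S4)** If $(H,C)$ is balanced and $H$ has a nondegenerate antisymmetric pairing, then $(H,C^\perp)$ is balanced on $W^*$. Indeed, counting dimensions gives $\nu_{C^\perp}(W'^\perp)=\nu_C(W')$.

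**Lemma 3.1.** *Let $(H,C)$ be as in (S4). There are $r\ge1$ and a subspace $N\subset H^r$ such that*
$$(N\otimes W)\cap C^r=0=(N^\perp\otimes W)\cap C^r.$$
*The same then holds for every multiple of $r$.*

*Proof.* After doubling the system, assume $\dim H=2s$. Put $\tilde W=W\oplus W^*$ and $\tilde C=C\oplus C^\perp$. This system is balanced by (S3) and (S4). Consider the maps
$$f\otimes1:\tilde C\to k^s\otimes\tilde W,\qquad f\in\operatorname{Hom}(H,k^s),$$
between spaces of equal dimension. Given $V'\subset\tilde C$, let $W'$ be minimal with $V'\subset H\otimes W'$. The images of $V'$ span $k^s\otimes W'$, and $s\dim W'\ge\dim V'$ by balance.

By (Q2) there is $f:H^r\to k^{sr}$ for which $f\otimes1$ is an isomorphism on $\tilde C^r$. Put $N=\ker f$. Then $N\otimes W$ is a complement to $C^r$, and $N\otimes W^*$ is a complement to $(C^\perp)^r$. Taking annihilators in the second statement finishes the proof. ∎

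For an isogeny $\phi:B\to B'$ over a totally imaginary number field $M$, define the logarithmic Selmer ratio
$$\nu_M(\phi)=\sum_w\log_\ell\frac{\#\operatorname{coker}\phi(M_w)}{\#\ker\phi(M_w)},$$
where $w$ runs over all places. It is additive under composition. It vanishes on endomorphisms: by Haar measure each local ratio is then $|\det d\phi|_w^{-1}$, and the product formula applies. Hence it depends only on $B$ and $B'$. Write $\nu_M(W')=\nu_M(B\to B/W')$.

Suppose $\mu_\ell\subset M$ and $W\subset B(M)[\ell]$. Let $w$ run over a finite set of primes containing the bad primes and those above $\ell$, and put
$$H_M=\bigoplus_wH(M_w),\qquad C_M=\bigoplus_w\ker\bigl(H(M_w)\otimes W\to H^1(M_w,B)\bigr).$$
Then
$$\nu_{C_M}(W')=\nu_M(W').\tag{1}$$
To see this, note that the $w$-component of $C_M\cap(H_M\otimes W')$ is the local cokernel of $B\to B/W'$. Also, $\dim H(M_w)$ is $2$ for $w\nmid\ell$ and $2+[M_w:\mathbf Q_\ell]$ for $w\mid\ell$. The extra terms at $\ell$ match the contribution of the $[M:\mathbf Q]/2$ complex places.

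**Lemma 3.2.** *Every $K$-isogeny class contains an abelian variety $A$ with the following property:*

$(*)$ *every finite extension of $K$ lies in a totally imaginary number field $M\supset K(A[\ell],\mu_\ell)$ such that $\nu_M(W')\le0$ for all $W'\subset A[\ell]$.*

*Property $(*)$ is preserved by finite extension of $K$.*

*Proof.* Let $A_1,\dots,A_s$ represent the class. Take a totally imaginary finite Galois extension $M/K$ containing $\mu_\ell$ and all the fields $K(A_j[\ell])$. Choose $j$ maximizing $\nu_M(A_1\to A_j)$. Then every $K$-isogeny with source $A_j$ has $\nu_M\le0$.

By (1) and (S1), the subspaces of $A_j[\ell]$ on which $\nu_M$ is maximal are closed under sums. The function $\nu_M$ is $G_K$-invariant, so the largest such subspace is $G_K$-stable. The maximum is therefore at most $0$.

Along an increasing sequence of fields $M$ exhausting $\bar K$, some $j$ occurs infinitely often. Take $A=A_j$. ∎

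## 4. The specialization theorem

Assume $\mu_\ell\subset K$. Let $m>1$ be a power of $\ell$, fix a generator $\zeta$ of $\mu_m$, and identify $\zeta^{m/\ell}$ with $1\in k$.

Suppose the group scheme $\mu_m$ acts on an abelian variety $B$. The twist $B^{(d)}$ has the same geometric points as $B$, with Galois action
$$g*b=\frac{g(d^{1/m})}{d^{1/m}}\cdot g(b).$$

Let $a_1,\dots,a_n\in K$ be distinct, with $n\ge1$, and let $U=\mathbf A^1_K\setminus\{a_1,\dots,a_n\}$, with coordinate $t$. Let $\mathcal A/U$ be a nonzero abelian scheme. Let $\varpi$ be an endomorphism of $\mathcal A$ with $\varpi^2=\pm\ell$ whose kernel is a constant group $W$. Let $\sigma\in G_K$ generate a closed subgroup isomorphic to $\hat{\mathbf Z}$. We make three hypotheses.

**(H1)** There is an abelian variety $B/K$ with commuting actions of $\mu_m$ and $\varpi$, such that $\zeta-1$ is an isogeny and $(\mathcal A,\varpi)\cong(B^{(t)},\varpi)$ over $K((1/t))$.

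This identifies $B[\varpi]$ with $W$, and both $\mu_m$ and $G_K$ act trivially on it.

**(H2)** $\sigma$ has no eigenvalue $1$ on $H^1(U_{\bar K},V_\ell\mathcal A)$.

Let $K_\sigma$ be the fixed field of $\sigma$. Choose $u\in K_\sigma^\times$ whose Kummer character takes the value $1\in k$ on $\sigma$. Put
$$H_\infty=H\bigl(K_\sigma((1/t))\bigr)=k[u]\oplus k[t],$$
$$C_\sigma=\bigl\{[t]\otimes(\zeta-1)b+[u]\otimes(\sigma-1)b\ :\ b\in B(\bar K),\ (\zeta-1)b\in W,\ (\sigma-1)b\in W\bigr\}.$$
Here and below $k[a]$ denotes the line spanned by the class $[a]$. Write $\nu_\sigma=\nu_{C_\sigma}$, and compute $\nu_M$ on $B$.

**(H3)** Every finite extension of $K$ lies in a totally imaginary number field $M$ such that, for some integer $\lambda\ge0$,
$$\nu_M(W')+\lambda\nu_\sigma(W')\le0\quad\text{for all }W'\subset W.$$

**Theorem 4.1.** *Under (H1)–(H3) there is a finite extension $F/K$ with the following property. Outside any given finite set of primes of $F$ there is a prime $\mathfrak p_0$, and there is $\tau\in U(F)$ with $v_{\mathfrak p_0}(\tau)=-1$, such that $\operatorname{Sel}_{\ell^\infty}(\mathcal A_\tau/F)$ is finite. In particular, $\mathcal A_\tau(F)$ is finite.*

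We begin with a local computation.

**Lemma 4.2.** *Let $\Phi\supset K$ be a complete discretely valued field over which $B$ has good reduction. Suppose its residue field has characteristic different from $\ell$ and absolute Galois group $\hat{\mathbf Z}$, generated by $g$. Let $d\in\Phi$ have valuation $-1$, and let $\varepsilon$ be a unit with $[\varepsilon](g)=1$. Then the kernel of $H^1(\Phi,W)\to H^1(\Phi,B^{(d)}[\ell^\infty])$ is*
$$\bigl\{[d]\otimes(\zeta-1)b+[\varepsilon]\otimes(g-1)b\ :\ (\zeta-1)b\in W,\ (g-1)b\in W\bigr\}.$$
*It has dimension $\dim W$, and only points $b\in B[\ell m]$ occur. If $g$ is trivial on $B[\ell m]$, it equals $[d]\otimes W$.*

*Proof.* Since $\zeta-1$ is an isogeny, $\sum_{j<m}\zeta^j=0$ on $B$. Thus $m$ kills $\ker(\zeta-1)$, and $\ell m$ kills each $b$ above.

Choose an inertia element multiplying $d^{1/m}$ by $\zeta$, and a lift of $g$ fixing $d^{1/m}$. They act on $B^{(d)}[\ell^\infty]$ as $\zeta$ and $g$, and they are dual to the basis $[d],[\varepsilon]$ of $H(\Phi)$. Their common fixed points form the finite group $G=B^{(d)}(\Phi)[\ell^\infty]$.

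The kernel consists of the coboundaries of the points $b$ with $\varpi b\in G$, which gives the formula. Its order is $\#(G/\varpi G)=\#G[\varpi]=\#W$. The last assertion follows from the surjectivity of $\zeta-1$. ∎

Over a $p$-adic field with $p\ne\ell$, this kernel is the usual Kummer image for $\varpi$.

### Proof of Theorem 4.1

Put $D=\mathcal A[\ell^\infty]$. The sequence $0\to W\to D\xrightarrow{\varpi}D\to0$ gives maps $\iota:H^1(W)\to H^1(D)$ and $\delta:H^1(D)\to H^2(W)$.

**Step 1. Cohomology over $K_\sigma$.** Put $\Gamma=\pi_1(U_{K_\sigma})$. It is an extension of $\hat{\mathbf Z}$ by the free profinite group $\Pi=\pi_1(U_{\bar K})$. Kummer theory and the Hochschild–Serre spectral sequence show that

* $Z=H^1(\Gamma,k)$ has basis $[u],[t-a_1],\dots,[t-a_n]$;
* $H^2(\Gamma,k)$ has basis $[u]\cup[t-a_i]$, for $1\le i\le n$.

Restriction to $K_\sigma((1/t))$ is a surjection $Z\to H_\infty$, written $z\mapsto z_\infty$. It sends each $[t-a_i]$ to $[t]$.

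The group $D^\Pi$ is finite by (H1). The group $H^1(\Pi,D)$ is the quotient of $H^1(\Pi,V_\ell\mathcal A)$ by a lattice, so it has finitely many $\sigma$-invariants by (H2). Hence $H^1(\Gamma,D)$ is finite. So is the $\mathbf Z[\varpi]$-module
$$\mathcal X=\ker\bigl(H^1(\Gamma,D)\to H^1(K_\sigma((1/t)),D)\bigr).$$
It has two properties.

**(a)** For $z\in Z\otimes W$, we have $\iota z\in\mathcal X$ if and only if $z_\infty\in C_\sigma$. This is Lemma 4.2.

**(b)** If $\eta\in\mathcal X$ and $\delta\eta=0$, then $\eta\in\varpi\mathcal X$. Indeed, write $\eta=\varpi\eta'$ in $H^1(\Gamma,D)$. The restriction of $\eta'$ at infinity is killed by $\varpi$, so it equals $\iota z_\infty$ for some $z\in Z\otimes W$. Then $\eta'-\iota z\in\mathcal X$ and $\varpi(\eta'-\iota z)=\eta$.

For $\eta\in\mathcal X$, define $w_i(\eta)\in W$ by
$$\delta\eta=\sum_i\bigl([u]\cup[t-a_i]\bigr)\otimes w_i(\eta).\tag{2}$$

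**Step 2. Descent to a number field.** Cohomology over $K_\sigma$ is the direct limit of cohomology over its finite subextensions. Since $\mathcal X$ is finite, there is a finite extension $F_1/K$ inside $K_\sigma$, containing $u$, with these properties:

* $\mathcal X$ lifts $\mathbf Z[\varpi]$-linearly to $H^1(\pi_1(U_{F_1}),D)$;
* the lifts vanish over $F_1((1/t))$ and satisfy (2);
* whenever $\iota z\in\mathcal X$, its lift is the class $\iota z$ formed over $F_1$;
* $\Omega_1=F_1(B[\ell m],\mu_{\ell m},u^{1/\ell})$ is cyclic over $F_1$, with generator $\sigma$.

We identify $\mathcal X$ with its lift.

We claim that each prime $v$ of $F_1$ has a radius $\rho_v\ge1$, equal to $1$ for almost all $v$, with the following property. If $\tau$ lies in a finite extension $\Phi$ of $F_{1,v}$ and $|\tau|_v>\rho_v$, then over $\Phi$
$$(\mathcal A_\tau,\varpi)\cong(B^{(\tau)},\varpi),\qquad \eta(\tau)=0\ \ (\eta\in\mathcal X),\qquad[\tau-a_i]=[\tau],\tag{3}$$
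and the isomorphism is the identity on $W$.

Over $F_1((1/t))$, these statements for $t$ are witnessed by an isomorphism of abelian varieties, points on finitely many finite étale torsors, and $\ell$-th roots of the $1-a_i/t$. These data are algebraic over $F_1(t)$. They are therefore defined over an $F_1$-algebra generated by finitely many algebraic Laurent series in $1/t$. By Eisenstein's theorem on algebraic power series, the generators converge for $|t|_v>\rho_v$, with $\rho_v=1$ for almost all $v$. Evaluation at $\tau$ proves the claim.

Fix $a_0\in U(K)$. Choose a finite set $S$ of primes of $F_1$, containing those above $\ell$, such that outside $S$:

* $B$ has good reduction, $u$ is a unit, and $\rho_v=1$;
* $a_0,\dots,a_n$ are integral and have distinct reductions.

Enlarge $S$ so that $\mathcal A$, $\varpi$ and all classes of $\mathcal X$ extend over
$$\mathcal U=\mathbf A^1_{\mathcal O_{F_1,S}}\setminus\{a_1,\dots,a_n\}.$$
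The extension $\Omega_1/F_1$ is unramified at the primes outside $S$.

**Step 3. The field $F$ and a Lagrangian.** Choose $M\supset\Omega_1$ and $\lambda$ as in (H3). Form $(H_M,C_M)$ using the primes above $S$. We have $\nu_M(W)=0$ because $\varpi$ is an endomorphism, and $\nu_\sigma(W)=0$ by Lemma 4.2. Hence
$$(H,C)=(H_M\oplus H_\infty^\lambda,\ C_M\oplus C_\sigma^\lambda)$$
is balanced. Give $H_M$ the sum of the Hilbert pairings. Give $H_\infty$ the tame symbol evaluated at $\sigma$, with the same sign convention. By Lemma 3.1 there are a positive multiple $h$ of $\ell$ and a subspace $N\subset H^{2h}$ with
$$(N\otimes W)\cap C^{2h}=0=(N^\perp\otimes W)\cap C^{2h}.\tag{4}$$

Choose a field $F/F_1$ that is totally ramified at some prime outside $S$ and satisfies
$$F\otimes_{F_1}F_{1,v}\cong(M\otimes_{F_1}F_{1,v})^{4h}$$
for all $v\in S$ and all archimedean $v$. It exists by weak approximation on a defining polynomial and Krasner's lemma. It is totally imaginary and linearly disjoint from $\Omega_1$.

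From now on $S$ also denotes the set of primes of $F$ above $S$. The extension $\Omega=F\Omega_1$ of $F$ is cyclic, with a generator that we again call $\sigma$. It splits completely at $S$ and is unramified elsewhere.

Choose a set $R$ of $1+4h\lambda$ primes outside $S$ with Frobenius $\sigma$ in $\Omega$. Put $\Sigma=S\cup R$. For $v\in R$ choose $t_v\in F_v$ of valuation $-1$, and identify $H_\infty$ with $H(F_v)$ by $[u]\mapsto[u]$, $[t]\mapsto[t_v]$. This respects the pairings, because $u$ and $-1$ have $\ell$-th roots in $\Omega$. Thus
$$H_\Sigma:=\bigoplus_{v\in\Sigma}H(F_v)=(H_M\otimes k^{4h})\perp(H_\infty\otimes k^R),$$
where $k^{4h}$ and $k^R$ carry the dot product.

Let $\mathbf 1=(1,\dots,1)\in k^R$ and $k^R_0=\mathbf 1^\perp$. Since $\#R\equiv1\pmod\ell$, we have $k^R=k^R_0\perp k\mathbf 1$. Put
$$H'=(H_M\otimes k^{4h})\perp(H_\infty\otimes k^R_0),\qquad C'=(C_M\otimes k^{4h})\oplus(C_\sigma\otimes k^R_0).$$
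Then $H_\Sigma=H'\perp(H_\infty\otimes\mathbf 1)$. By a Lagrangian we mean a subspace equal to its orthogonal complement.

*Claim. There is a Lagrangian $\Lambda'\subset H'$ with*
$$(\Lambda'\otimes W)\cap C'=0.\tag{5}$$

The space $k^4$ has the Lagrangian spanned by $(1,0,\alpha,\beta)$ and $(0,1,\beta,-\alpha)$, where $\alpha^2+\beta^2=-1$. So $k^{4h}$ has a Lagrangian $I_0$. The space $k^R_0$ also has a Lagrangian $I_1$. For odd $\ell$ it is isometric to $k^{4h\lambda}$ by Witt cancellation, and for $\ell=2$ it is alternating.

Moreover $H'$ is alternating. For odd $\ell$ this follows from antisymmetry. For $\ell=2$ it holds because $-1$ is a square in $M$ and $k^R_0$ is alternating.

Put $I=(H_M\otimes I_0)\oplus(H_\infty\otimes I_1)$, a Lagrangian of $H'$. Choose bases of $I_0,I_1$ and the dual bases of the quotients. They identify both $I$ and $H'/I$ with $H^{2h}$, compatibly with the pairing. They also identify both $C'\cap(I\otimes W)$ and the image of $C'$ in $(H'/I)\otimes W$ with $C^{2h}$.

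Since $H'$ is symplectic, it has a Lagrangian $\Lambda'$ with $\Lambda'\cap I=N$. The image of $\Lambda'$ in $H'/I$ is $N^\perp$. By the second equality in (4), an element of $(\Lambda'\otimes W)\cap C'$ lies in $I\otimes W$. By the first equality it is zero. This proves the claim.

We obtain a Lagrangian
$$\Lambda=\Lambda'\oplus k\cdot([u]\otimes\mathbf 1)\subset H_\Sigma.$$

**Step 4. Auxiliary primes.** Consider finite sets $Q$ of primes outside $\Sigma$ that split completely in $\Omega$, together with elements $t_\mathfrak q\in F_\mathfrak q$ of valuation $-1$. Let $\mathcal G(Q)\subset H(F)$ be the finite group of classes that are unramified outside $\Sigma\cup Q$ and lie in $k[t_\mathfrak q]$ at each $\mathfrak q\in Q$. It contains $[u]$.

Each line $k[t_\mathfrak q]$ is isotropic, since $-1$ is an $\ell$-th power in $F_\mathfrak q$. By Hilbert reciprocity, the image of $\mathcal G(Q)$ in $H_\Sigma$ is isotropic.

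*We first make this image equal to $\Lambda$.* Let $\beta_0=0,\beta_1,\dots,\beta_s$ span $\Lambda$. Each $\beta_j$ is orthogonal to $[u]\otimes\mathbf 1$, so the sum of its valuations at $R$ is $0$ modulo $\ell$. Choose local representatives for which this sum is exactly $0$.

By Dirichlet's theorem for ray classes, we can successively choose $b_j\in F^\times$ and distinct primes $\mathfrak q_j\notin\Sigma$ such that:

* $b_j$ closely approximates the representatives of $\beta_j$ at $\Sigma$;
* $b_j$ is an $\ell$-th power at $\mathfrak q_0,\dots,\mathfrak q_{j-1}$;
* the divisor of $b_j$ outside $\Sigma$ is $\mathfrak q_j$.

Artin reciprocity shows that $\mathfrak q_j$ splits completely in $\Omega$. For $i<j$, Hilbert reciprocity and the isotropy of $\Lambda$ give $(b_i,b_j)_{\mathfrak q_j}=0$. So $b_i$ is an $\ell$-th power at $\mathfrak q_j$.

Take $Q=\{\mathfrak q_0,\dots,\mathfrak q_s\}$ and $t_{\mathfrak q_j}=b_j^{-1}$. Every $[b_j]$ lies in $\mathcal G(Q)$. The image of $\mathcal G(Q)$ is isotropic and contains $\Lambda$, so it equals $\Lambda$. The kernel of $\mathcal G(Q)\to\Lambda$ contains $[b_0]\ne0$.

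*We next shrink the kernel.* Let $[c]\ne0$ lie in it. Since $[c]$ vanishes at $R$ and $[u]$ does not, the two classes are independent. As $\Omega/F$ is cyclic and contains $u^{1/\ell}$, Kummer theory gives $c^{1/\ell}\notin\Omega$. By Chebotarev's theorem, there is a prime $\mathfrak q\notin\Sigma\cup Q$ that splits completely in $\Omega$ and at which $[c]\ne0$. We have:

$(\dagger)$ *For any such $\mathfrak q$ and any choice of $t_\mathfrak q$, the group $\mathcal G(Q\cup\{\mathfrak q\})$ is a complement to $k[c]$ in $\mathcal G(Q)$.*

Indeed, for $[b]\in\mathcal G(Q\cup\{\mathfrak q\})$, all symbols $(b,c)_v$ with $v\ne\mathfrak q$ vanish. Hence $(b,c)_\mathfrak q=0$, so $[b]$ is unramified at $\mathfrak q$. Being in $k[t_\mathfrak q]$, it is zero there. Thus $\mathcal G(Q\cup\{\mathfrak q\})$ is the kernel of the map from $\mathcal G(Q)$ to the unramified line of $H(F_\mathfrak q)$. This map is nonzero on $[c]$, which proves $(\dagger)$.

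Apply $(\dagger)$ until the kernel of $\mathcal G(Q)\to\Lambda$ is a single line $k[c]$. Fix this $Q$. Choose a prime $v_0\notin\Sigma\cup Q$ that splits completely in $\Omega$ and at which $[c]\ne0$.

**Step 5. The choice of $\tau$.** Apply (Q1) to the forms $y,\ x-a_1y,\dots,x-a_ny$. Let $\Sigma'$ contain $\Sigma\cup Q\cup\{v_0\}$ and the primes to be avoided. For $v\in S$, let $t_v$ be an $m$-th power with $|t_v|_v>\rho_v$. Require $(x,y)$ to be sufficiently close to

* $(t_v,1)$ at $v\in\Sigma\cup Q$;
* $\pi^{-1}(a_0,1)$ at $v_0$, where $\pi$ is a uniformizer;
* $(a_0,1)$ at the other primes of $\Sigma'$.

Let $\mathfrak p_0,\mathfrak p_1,\dots,\mathfrak p_n$ be the resulting primes. Put $\tau=x/y$ and $Q^+=Q\cup\{\mathfrak p_0\}$. Then
$$v_{\mathfrak p_0}(\tau)=-1,\qquad v_{\mathfrak p_i}(\tau-a_j)=\delta_{ij}\quad(1\le i,j\le n).$$
The statements (3) hold at $\Sigma\cup Q^+$. At all primes outside $\Sigma\cup Q^+\cup\{\mathfrak p_1,\dots,\mathfrak p_n\}$, we have $\tau\in\mathcal U(\mathcal O_v)$.

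The element $y$ has divisor $\mathfrak p_0v_0^{-1}$ and is close to $1$ at $\Sigma\cup Q$. By Artin reciprocity, $\mathfrak p_0$ and $v_0$ have the same Frobenius in the abelian extension $\Omega(c^{1/\ell})/F$. So $(\dagger)$ applies with $t_{\mathfrak p_0}=\tau$, and gives
$$\mathcal G(Q^+)\xrightarrow{\ \sim\ }\Lambda.\tag{6}$$

Next apply Hilbert reciprocity to $(u,\tau-a_i)$. The primes of $R$ all contribute the same nonzero value, and $\#R\equiv1\pmod\ell$. The only other prime that can contribute is $\mathfrak p_i$. It follows that, for $1\le i,j\le n$,
$$(u,\tau-a_j)_{\mathfrak p_i}\ne0\iff i=j.\tag{7}$$

Let $\mathcal S\subset H^1(F,D_\tau)$ be the group of classes that vanish in $H^1(F_v,\mathcal A_\tau)$ for all $v\notin\{\mathfrak p_1,\dots,\mathfrak p_n\}$. It contains $\operatorname{Sel}_{\ell^\infty}(\mathcal A_\tau/F)$.

Let $\mathcal X(\tau)$ be the image of $\mathcal X$ under specialization. Its classes vanish at $\Sigma\cup Q^+$ by (3). At the other primes under consideration they are unramified and $\mathcal A_\tau$ has good reduction. Hence $\mathcal X(\tau)\subset\mathcal S$. We finish the proof by showing that equality holds.

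**Step 6. The first descent: $\mathcal S[\varpi]\subset\mathcal X(\tau)$.** An element of $\mathcal S[\varpi]$ has the form $\iota\xi$ with $\xi\in H(F)\otimes W$. By (3) and Lemma 4.2, the class $\xi$ satisfies these conditions:

* its image in $H_\Sigma\otimes W$ lies in $C'\oplus(C_\sigma\otimes\mathbf 1)$;
* it lies in $[\tau]\otimes W$ at each prime of $Q^+$;
* it is unramified outside $\Sigma\cup Q^+\cup\{\mathfrak p_1,\dots,\mathfrak p_n\}$.

For $z\in Z\otimes W$, the specialization $z(\tau)$ satisfies the last two conditions. Its image in $H_\Sigma\otimes W$ is $z_\infty\otimes\mathbf 1$, which has zero $H'$-component.

Choose $z$ so that $\xi-z(\tau)$ is unramified at $\mathfrak p_1,\dots,\mathfrak p_n$. Then $\xi-z(\tau)\in\mathcal G(Q^+)\otimes W$. Its $H'$-component lies in $(\Lambda'\otimes W)\cap C'$, which is zero by (5). By (6), it follows that $\xi-z(\tau)\in[u]\otimes W$.

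After changing $z$, we therefore have $\xi=z(\tau)$. The first condition now gives $z_\infty\in C_\sigma$. So $\iota z\in\mathcal X$ by (a), and $\iota\xi\in\mathcal X(\tau)$.

**Step 7. All higher descents.** We show that $\mathcal S[\varpi^j]\subset\mathcal X(\tau)$ by induction on $j$. Let $\theta\in\mathcal S[\varpi^j]$. By induction, $\varpi\theta=\eta(\tau)$ for some $\eta\in\mathcal X$. Thus $\delta(\eta(\tau))=0$.

Specialize (2) and take local invariants at $\mathfrak p_1,\dots,\mathfrak p_n$. By (7), every $w_i(\eta)$ is zero, so $\delta\eta=0$. By (b), $\eta=\varpi\eta'$ with $\eta'\in\mathcal X$. Then $\theta-\eta'(\tau)\in\mathcal S[\varpi]$, and Step 6 gives $\theta\in\mathcal X(\tau)$.

Hence $\mathcal S=\mathcal X(\tau)$ is finite. ∎

## 5. From specializations to field extensions

Let $X\to Y\to\mathbf P^1$ be covers of smooth projective geometrically connected curves over $K\supset\mu_\ell$. Assume that $X\to Y$ is cyclic of degree $\ell$, with generator $\gamma$. Assume also that $X\to\mathbf P^1$ is étale over $U$ and totally ramified over $\infty$.

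Let $P=(\gamma-1)\operatorname{Jac}X$ be the Prym variety, and suppose $P\ne0$. For a nonzero abelian variety $A/K$, put
$$\mathcal P_A=\ker\bigl(\operatorname{Tr}:\operatorname{Res}_{X_U/U}A\to\operatorname{Res}_{Y_U/U}A\bigr).$$
Call $\sigma\in G_K$ *distinguishing* if it is a Frobenius element at a good prime $\mathfrak p\nmid\ell$ where $A$ and $P$ have coprime Frobenius polynomials. Such an element generates a copy of $\hat{\mathbf Z}$.

**Proposition 5.1.** *Let $(\mathcal A,\varpi)$ be as in §4, with $\mathcal A$ isogenous to a power of $\mathcal P_A$. Suppose (H1) and (H3) hold for a distinguishing $\sigma$. Then every abelian variety $J$ that is $K$-isogenous to $P$ is separated from $A$ in degree $\ell$.*

The hypothesis depends only on the $K$-isogeny class of $A$.

*Proof.* We have
$$H^1(U_{\bar K},V_\ell\mathcal P_A)=V_\ell A\otimes(\gamma-1)H^1(X_{U,\bar K},\mathbf Q_\ell).$$
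The eigenvalues of $\sigma$ on this space are quotients $\alpha/\beta$. Here $\alpha$ is a Frobenius eigenvalue of $A$, and $\beta$ is either a Frobenius eigenvalue of $P$ or $N\mathfrak p$ times a root of unity. None of these quotients is $1$, so (H2) holds.

Take $F,\tau,\mathfrak p_0$ from Theorem 4.1, with $\mathfrak p_0$ of large residue characteristic. Let $e=\deg(X/\mathbf P^1)$. Over $K((1/t))$, the cover $X$ is obtained by adjoining $(ct)^{1/e}$ for some $c\in K^\times$. By the convergence argument of Step 2, its fibre over $\tau$ is obtained over $F_{\mathfrak p_0}$ by adjoining $(c\tau)^{1/e}$. Hence $X_\tau=\operatorname{Spec}L$ and $Y_\tau=\operatorname{Spec}L_0$ for fields $L\supset L_0\supset F$ totally ramified at $\mathfrak p_0$. The extension $L/L_0$ is cyclic of degree $\ell$.

Compose $x\mapsto[\gamma x-x]$ with an isogeny $P\to J$. This gives a nonconstant morphism $X\to J$. It sends the tautological point of $X_\tau(L)$ to a point of $J(L)$ with trace zero to $L_0$. By Northcott's theorem, $J$ has only finitely many torsion points of degree at most $e$ over $F$. So our point has infinite order for all but finitely many $\tau$, and we exclude these by taking $\mathfrak p_0$ large. Thus $\operatorname{rank}J(L)>\operatorname{rank}J(L_0)$.

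The trace-zero subgroup of $A(L)$ is $(\mathcal P_A)_\tau(F)$, which is finite. So for $x\in A(L)$ and $g\in\operatorname{Gal}(L/L_0)$, the point $gx-x$ is torsion. It reduces to zero above $\mathfrak p_0$, because $g$ lies in the inertia group. Reduction is injective on torsion there, since the absolute ramification index is $e$ and the residue characteristic is large. Hence $gx=x$, and $A(L)=A(L_0)$. ∎

A *tower* is a pair of double covers $X\to Y\to\mathbf P^1$ whose composite is totally ramified over $\infty$.

**Proposition 5.2.** *Let $\ell=2$. Consider a tower over $K$ with nonzero Prym variety and with all branch points in $\mathbf P^1(K)$. Let $A$ satisfy $(*)$, and let $\sigma$ be distinguishing. Suppose that either*

1. *$A[2]\subset A(K)$, or*
2. *$A$ is an elliptic curve, $[K(A[2]):K]=2$, and $\sigma$ acts nontrivially on $A[2]$.*

*Then the hypothesis of Proposition 5.1 holds.*

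*Proof.* Rescale $t$ so that $X$ is given over $K((1/t))$ by adjoining $t^{1/4}$. Take $m=4$ and $\zeta=i$.

We have $\mathcal P_A=A\otimes\mathcal R$, where $\mathcal R$ is the rank two lattice spanned by the differences $(x)-(\gamma x)$ in a geometric fibre. Identify $\mathcal R$ with $\mathbf Z[i]$ by sending $(\varepsilon t^{1/4})-(-\varepsilon t^{1/4})$ to $\varepsilon$, for $\varepsilon\in\mu_4$. Then $\pi_1(U)$ acts through the group generated by multiplication by $i$ and complex conjugation. Over $K((1/t))$ we have $\mathcal P_A=(A\otimes\mathbf Z[i])^{(t)}$, where $G_K$ acts naturally on $\mathbf Z[i]$.

*The family.* Put $f_j=(1-i)^j$ and $\mathcal R^j=f_j\mathbf Z[i]$ for $j\in\mathbf Z$. Let $T=T_2A$. In case 1 put $T'=2T$. In case 2 let $T'\subset T$ be the preimage of the Galois-fixed line in $T/2T$. In both cases $G_K$ acts trivially on $T/T'$ and on $T'/2T$. Define
$$\mathcal T^j=T\otimes\mathcal R^j+T'\otimes\mathcal R^{j-1}.$$
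Then $\mathcal T^{j+1}=(1-i)\mathcal T^j$ and $\mathcal T^{j+2}=2\mathcal T^j$. The group $\pi_1(U)$ preserves these lattices and acts trivially on $W_j=\mathcal T^j/\mathcal T^{j+1}$.

The lattice $\mathcal R^{j-1}$ has basis $f_j,f_{j-1}$, and $\mathcal R^j$ has basis $f_j,2f_{j-1}$. Therefore
$$\mathcal T^{j+1}=T'f_j\oplus2Tf_{j-1},\qquad W_j=(T/T')f_j\oplus(T'/2T)f_{j-1}.\tag{8}$$

Let $\mathcal A_j$ be the abelian scheme, $2$-power isogenous to $\mathcal P_A$, with Tate module $\mathcal T^j$. Put
$$\mathcal A=\mathcal A_1\times\mathcal A_2,\qquad\varpi(x_1,x_2)=(x_2,2x_1).$$
Then $\varpi^2=2$, and its kernel is the constant group $W_0\oplus W_1$. The same lattices define varieties $B_j$ isogenous to $A\otimes\mathbf Z[i]$, and (H1) holds with $B=B_1\times B_2$.

*Verification of (H3).* Choose $M\ni i$ as in $(*)$. The conditions $C_M$ and $C_\sigma$ decompose along the subgroups $W_j\subset B_{j+1}$. By (S3), it suffices to find one $\lambda$ that gives a balanced system on each $W_j$.

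In case 1, (8) identifies $W_j$ over $M$ with $A[2]$ in one factor of $A\times A$. So $\lambda=0$ works.

In case 2, let $A'$ be the curve with Tate module $T'$. Over $M$, (8) identifies $W_j$ with the product of the kernels of the dual $2$-isogenies $A'\to A$ and $A\to A'$. By $(*)$, their values of $\nu_M$ are $s$ and $-s$ respectively, for an integer $s\ge0$. Thus $\nu_M(W_j)=0$, and the line $W^+=(T/T')f_j$ has $\nu_M(W^+)=s$. By (S1), every other line of the plane $W_j$ has $\nu_M\le-s\le0$.

Both $i-1$ and $\sigma-1$ induce maps $W_{j-1}\to W_j$, and the first is an isomorphism. Put $\Theta=(\sigma-1)(i-1)^{-1}$. On $W_j$ we have
$$C_\sigma=\{[t]\otimes w+[u]\otimes\Theta w:w\in W_j\}.$$
So $\nu_\sigma\le0$, with equality exactly on the $\Theta$-stable subspaces.

For $x\in T\setminus T'$,
$$\Theta(xf_j)\equiv\bigl((\sigma-1)x\bigr)f_{j-1}\pmod{W^+}.$$
The right side is nonzero, because $\sigma$ acts nontrivially on $A[2]$. Hence $\nu_\sigma(W^+)=-1$, and $\lambda=s$ works. ∎

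## 6. Proofs of the main results

**Lemma 6.1.** *Every admissible abelian variety is isogenous over $\bar K$ to the Prym variety of a tower.*

*Proof.* Write an elliptic or hyperelliptic curve as $X:y^2=f(x)$ with $\deg f$ odd. Take $Y$ to be the $x$-line and $t=x^2$. This tower has Prym variety $\operatorname{Jac}X$. It covers dimensions $1$ and $2$, since a simple abelian surface over $\bar K$ is isogenous to a genus two Jacobian.

In dimension $3$, the image of the Prym map in (Q5) contains a nonempty open set. Every isogeny class is dense in that moduli space, because $\mathrm{Sp}_6(\mathbf Q)$ is dense in $\mathrm{Sp}_6(\mathbf R)$. So the threefold is isogenous over $\mathbf C$ to the Prym variety of a ramified double cover $X\to Y$ of a genus one curve. Spreading out and specializing gives such a cover and isogeny over $\bar K$. Let $t$ be a function of degree two on $Y$ with a double pole at one of the branch points. ∎

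**Proof of Theorem C.** (1) Replace $A$ by a $K$-isogenous variety satisfying $(*)$ for $\ell=2$. Enlarge $K$ so that $A[2]$ is rational, and so that the tower of Lemma 6.1, its branch points, and the isogeny with $J$ are defined over $K$. A distinguishing $\sigma$ exists by (Q4). Apply Propositions 5.2 and 5.1.

(2) Enlarge $K$ so that $A$ and $B$ split up to isogeny into geometrically simple factors, with all homomorphisms defined over $K$. Let $J$ be a simple factor of $A$. Write
$$A\sim J^a\times A_1,\qquad B\sim J^b\times B_1,\qquad\operatorname{Hom}_{\bar K}(J,A_1\times B_1)=0.$$
Apply (1) to $J$ and $A_1\times B_1$. If this product is zero, use instead any elliptic curve not geometrically isogenous to $J$.

In the resulting extension $L/L_0$, the rank of $J$ grows by some $r>0$. The ranks of $A$ and $B$ grow by $ar$ and $br$. Hence $a=b$.

Doing this for every $J$ gives $B\sim A\times B_2$, where $B_2$ has rank zero over every finite extension. A nonzero abelian variety over $\bar{\mathbf Q}$ has a point of infinite order, so $B_2=0$. ∎

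**Proof of Theorem B.** By Theorem C(1), we may assume that $E$ and $A$ are geometrically isogenous. Then $V=\operatorname{Hom}_{\bar K}(E,A)\otimes\mathbf Q$ is a line over the field $\mathfrak k=\operatorname{End}_{\bar K}(E)\otimes\mathbf Q$, and $V^{G_K}=0$.

We may assume that the endomorphisms of $E$ are defined over $K$. Otherwise, let $K'$ be their quadratic field of definition. If $G_{K'}$ had nonzero invariants in $V$, it would act trivially. Then $\operatorname{Gal}(K'/K)$ would act semilinearly on $V$, and would have nonzero invariants by Hilbert 90. So the curves remain non-isogenous over $K'$.

Now $G_K$ acts on $V$ through a nontrivial character $\psi$ with values in the roots of unity of $\mathfrak k$. After a finite extension, $\psi$ has prime order $\ell\in\{2,3\}$. The value $3$ occurs only if $\mathfrak k=\mathbf Q(\sqrt{-3})$.

Over any finite extension on which $\psi$ stays nontrivial, (Q3) gives a good prime not above $\ell$ at which $E$ and $A$ have different traces. Their Frobenius polynomials have the same nonzero constant term, so they are coprime. In both constructions below $P=E$, so this supplies a distinguishing $\sigma$.

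*Case $\ell=2$.* Replace $A$ by a $K$-isogenous curve satisfying $(*)$. Replace $E$ by the quadratic twist of $A$ by $\psi$, to which it is $K$-isogenous. Then $E[2]\cong A[2]$.

After an extension of degree $1$ or $3$, we have $[K(A[2]):K]\le2$, and $\psi$ is still nontrivial. Choose a distinguishing $\sigma$. If it acts trivially on $A[2]$, replace $K$ by $K(A[2])$, over which $\sigma$ is still a Frobenius element.

Write $E:y^2=x(x^2+ax+b)$. Take $X=E$, let $Y$ be the $x$-line, and put
$$t=x^2+ax+b.$$
As in Belyi's argument, this choice sends the two possibly irrational branch points to a rational point. The finite branch points of $X\to\mathbf P^1$ are $0$, $b$ and $b-a^2/4$, and $\infty$ is totally ramified. Propositions 5.2 and 5.1 apply.

*Case $\ell=3$.* Here $\mu_3\subset K$. Up to $K$-isogeny, both curves have equations $y^2=x^3+d$. Adjoin the square roots of the two constants $d$. This leaves $\psi$ nontrivial.

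Now $A[\sqrt{-3}]$ is rational, and $E$ has an equation $x^3=f(t)$ with $f(t)=t(t-c)$ and $c\in K^\times$. Take $X=E$, $Y=\mathbf P^1$ and $m=3$. The family
$$\mathcal A=A^{(f)}\times A^{(f^2)},\qquad\varpi=\sqrt{-3},$$
is isogenous to $\mathcal P_A$. The kernel of $\varpi$ is the constant group $A[\sqrt{-3}]^2$.

In $K((1/t))$, the function $f$ is $t^2$ times a cube. So (H1) holds with $B=A\times A$, where $\zeta$ acts as $(\zeta^2,\zeta)$. Each of the two lines $A[\sqrt{-3}]$ is the kernel of an endomorphism of its factor, and therefore has $\nu_M=0$. By (1) and (S3), (H3) holds with $\lambda=0$. Proposition 5.1 applies. ∎

**Proof of Theorem A.** The variety $A$ is nonzero, since $E$ has positive rank over some finite extension. By Theorem C(2), $A$ is an elliptic curve. If it were not $K$-isogenous to $E$, Theorem B would give $L/L_0$ in which the rank of $E$ grows and that of $A$ does not. The two ranks would then differ over $L$ or over $L_0$. ∎

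**Proof of Corollary D.** Suppose the curves are not $K$-isogenous. Take $L/L_0$ from Theorem B, ramified above a large prime $p$, and take $x\in E(L)\setminus E(L_0)$. If $K(x)=K(x')$ with $x'\in A(\bar K)$, then $x'\in A(L)=A(L_0)$. This would give $K(x)\subset L_0$, a contradiction.

Since $L=L_0K(x)$, the field $K(x)$ is ramified above $p$. As $p$ can be arbitrarily large, there are infinitely many such fields. ∎
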